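\documentclass[a4paper,12pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage{fullpage}
\setlist[enumerate]{leftmargin=*,label=(\roman*),ref=(\roman*)}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{ex}[thm]{Example}

\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\F}{\mathbb F}
\newcommand{\T}{\mathbb T}
\newcommand{\bbP}{\mathbb P}
\newcommand{\cB}{\mathcal B}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cR}{\mathcal R}
\newcommand{\cV}{\mathcal V}
\newcommand{\id}{\mathrm{id}}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\hgt}{ht}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

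\begin{document}

\title{Autonomous quantum memories via local Gr\"obner reduction}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that a local, translation invariant and time independent Lindbladian can protect a quantum state against arbitrary weak local Markovian noise. On a torus of side $L$ the lifetime is at least $\exp(L/(\log L)^C)$, and at least $\exp(cL)$ if the noise consists of random jumps. This gives a dissipative memory of the kind proposed by Pastawski, Clemente and Cirac, whose existence was recently singled out as an open problem by Drechsler, Oreg and Aharonov. The result applies to the four-dimensional toric code and to every other translation invariant topological stabilizer code without point charges. The main step is to show that a code has an analogue of Toom's rule exactly when it has no point charges.
\end{abstract}
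\noindent\textbf{MSC2020:} Primary 81P73; Secondary 60K35, 13P10, 81S22
\\
\textbf{Keywords:} quantum memory, Lindbladian, stabilizer code, sweep rule, Gr\"obner basis, Toom contour

\section{Introduction}
Quantum error correction usually relies on an external controller, which measures, computes and acts according to a clock. It is natural to ask whether a homogeneous medium can do this work by itself. The four-dimensional toric code \cite{DKLP} does so when it is coupled to a cold bath \cite{AHHH}, and such thermal memories tolerate perturbations of the Hamiltonian, provided that the dynamics preserves the Gibbs state \cite{Uniform}. General noise preserves no such state. In 2011 Pastawski, Clemente and Cirac \cite{PCC} proposed to counter it by an engineered dissipation imitating Toom's rule \cite{Toom}, and supported their proposal by simulations.

Following Drechsler, Oreg and Aharonov \cite{DOA}, we call a memory \emph{fully autonomous} if it is protected against general local noise by a local, translation invariant and time independent Lindbladian. They point out that no example has been established in any dimension. In this paper we show that every translation invariant topological stabilizer code without point charges provides one. To do so, we first have to find a Toom rule for such a code.

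\subsection{Sweep rules}
Let $\F=\Z/2\Z$, let $o$ be the origin of $\Z^d$ and set $B_r=\{-r,\dots,r\}^d$. All distances are in the supremum norm. We place $b$ qubits at each site of $\Z^d$. Up to a phase, a Pauli operator $P_e$ is described by a function $e:\Z^d\to\F^{2b}$, which we call an \emph{error}. A function on $\Z^d$ is \emph{finite} if its support is.

A \emph{code} is given by $m$ finite Hermitian Pauli operators, all of whose translates commute. These translates are the \emph{checks}, so there are $m$ of them per site. The \emph{syndrome} of a possibly infinite error $e$ is the function $\partial e:\Z^d\to\F^m$ recording which checks anticommute with it. The code is \emph{topological} if every finite error with zero syndrome is a finite sum of checks. It has \emph{no point charges} if every finite syndrome is the syndrome of a finite error. Both notions are standard (see Haah \cite{Haah}). For instance, the end of a half-infinite string in the planar toric code is a point charge. The four-dimensional toric code is topological and has no point charges, and so are many codes defined by Koszul complexes (see Example~\ref{ex:Koszul}).

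Fix $w\in(0,\infty)^d$ with rationally independent coordinates and call $\langle w,y\rangle$ the \emph{height} of the site $y$. Distinct sites have distinct heights. Given $r\ge1$, we say that $x$ is a \emph{peak} of a syndrome $s$ if $s(x)\neq0$ and $s$ vanishes at all sites of $x+B_r$ higher than $x$.

\begin{defi}[Sweep rule]\label{def:sweep}
A \emph{sweep rule} of range $r$ assigns to each syndrome $s$ with a peak at $o$ a finite error $c(s)$, depending only on the restriction of $s$ to $B_r$, such that $g=\partial c(s)$ has the following properties.
\begin{enumerate}
\item\label{top} We have $g(o)=s(o)$, and $\supp g$ consists of sites of $B_r$ of height at most $0$.
\item\label{wall} For all $y\in\supp g$ and $j\in\{1,\dots,d\}$ there exists $z\in B_r\cap\supp s$ with $z_j\le y_j$.
\end{enumerate}
\emph{Updating} an error $e$ at $x$ means adding to it the corresponding translate of $c$ if $x$ is a peak of $\partial e$, and doing nothing otherwise.
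\end{defi}

In words, an update removes a peak and pushes the syndrome downwards, without crossing any coordinate hyperplane which bounds it locally from below.

\begin{thm}\label{th:rule}
A code admits a sweep rule if and only if it has no point charges.
\end{thm}

Rules of this type were suggested for the four-dimensional toric code in \cite{DKLP} and analysed in discrete time by Ahn \cite{Ahn}. Kubica and Preskill \cite{KP}, from whom we borrow the name, extended them to toric codes on other lattices (see also \cite{VBK}), and Ponarovsky \cite{Pon} recently studied the sweep rule for toric codes by means of Toom contours. These constructions rest on the geometry of a cell complex. For general topological codes, Selub, Bhardwaj and Lake \cite{SBL} built local decoders which drive each cluster of the syndrome into a corner, a principle going back to Bravyi and Haah \cite{BH}. Their decoders also handle point charges, but they use auxiliary classical bits, which are assumed to be noiseless. A sweep rule stores nothing. This is what will allow us to dispense with both reliable components and a clock.

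\subsection{Dissipative memories}
Fix a sweep rule and place the code on the torus $\T=(\Z/L\Z)^d$ with $L$ large. A \emph{code state} is a density matrix supported on the joint $+1$ eigenspace of the checks. It may be entangled with a reference system, on which nothing acts.

For $x\in\T$ let $\Pi_{x,s}$ be the projection on the outcome $s$ of the checks at the sites of $x+B_r$. Let $W_{x,s}$ be the Pauli operator which an update at $x$ applies in this case (the identity, if $s$ is not the restriction of a syndrome). We define
\begin{equation}\label{eq:L}
\cR_x(\rho):=\sum_sW_{x,s}\Pi_{x,s}\,\rho\,\Pi_{x,s}W_{x,s}^\dagger,\qquad\cL:=\sum_{x\in\T}(\cR_x-\id).
\end{equation}
Thus, $\cL$ is a translation invariant and time independent Lindbladian, whose local jump operators $W_{x,s}\Pi_{x,s}$ do not depend on $L$.

A \emph{noise of range $R$} is a family of Lindblad generators $\cV_x(\tau)$ for $x\in\T$, piecewise continuous in the time $\tau$, such that $\cV_x(\tau)$ acts on the qubits in $x+B_R$. These may contain Hamiltonian terms and need not be of Pauli type or translation invariant. We denote by $\cE_t$ the evolution generated by $\cL+\sum_x\cV_x(\tau)$ during $[0,t]$. To read the memory out, we run $\cL$ without noise for time $L$.

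\begin{thm}\label{th:memory}
Consider a topological code without point charges, and define $\cL$ by Eq.~\eqref{eq:L} using any of its sweep rules. For every $R$ there exist $\eta,c,C>0$ such that the following holds for all $L$ large enough, all $t\ge0$, all code states $\rho$ and every noise of range $R$.
\begin{enumerate}
\item\label{general} If $\|\cV_x(\tau)\|_\diamond\le\eta$ for all $x$ and $\tau$, then
\[\left\|e^{L\cL}\cE_t(\rho)-\rho\right\|_1\le(t+1)\exp\left(-L/(\log L)^C\right).\]
\item\label{jump} If $\cV_x(\tau)=p(\Phi_x(\tau)-\id)$ for some $p\in[0,\eta]$ and arbitrary channels $\Phi_x(\tau)$ on $x+B_R$, then
\[\left\|e^{L\cL}\cE_t(\rho)-\rho\right\|_1\le(t+1)e^{-cL}.\]
\end{enumerate}
In particular, fully autonomous quantum memories exist in dimension four.
\end{thm}

The closest earlier results are those of \cite{DOA}. Building on \cite{Ahn}, they treat the four-dimensional toric code under Pauli noise, with either synchronous updates or a Lindbladian periodic in time. In two dimensions there are local memories in discrete time, due to Balasubramanian, Davydova and Lake \cite{BDL} and, with translation invariance, to D\"unnweber, Styliaris and Trivedi \cite{DST}. The latter also outline a version in continuous time, but leave its proof open.

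\begin{rem}\label{rem:dither}
Adding a weak depolarising term to $\cL$ yields the bound of \ref{jump} for arbitrary weak local noise as well. We explain this in the appendix.
\end{rem}

\begin{rem}
Our jump operators are not the single-qubit flips simulated in \cite{PCC}. Their range comes from a compactness argument, so we do not obtain an explicit $\eta$. Moreover, in dimension at most three topological codes which encode qubits have point charges \cite{Haah}, so Theorem~\ref{th:memory} gives no memory there.
\end{rem}

\section{Preliminaries}\label{sec:prelim}
As in \cite{Haah}, we identify finite functions $\Z^d\to\F$ with elements of the ring $\F[x^\pm]$ of Laurent polynomials in $d$ variables. This ring acts on all functions on $\Z^d$ by convolution, and $\partial$ is a matrix over it. We write $\F[x]$ for the polynomials, that is, the finite functions supported in $\N^d$, where $0\in\N$. Let $M\subset\F[x^\pm]^m$ be the module of syndromes of finite errors and let $M_+=M\cap\F[x]^m$.

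\begin{lem}[Local constraints]\label{lem:H}
There is a matrix $H$ over $\F[x]$ such that $s:\Z^d\to\F^m$ is a syndrome if and only if $Hs=0$. In particular, if there are no point charges, then every finite $s$ with $Hs=0$ belongs to $M$.
\end{lem}
\begin{proof}
The row vectors $h$ with $h\partial=0$ form a module over the Noetherian ring $\F[x^\pm]$. As rows of $H$ we take finitely many generators, multiplied by a monomial so that their entries are polynomials. Clearly $H\partial e=0$ for every error $e$.

Conversely, $\partial e=s$ is a system of linear equations, each involving finitely many unknowns. It has a solution as soon as every finite linear relation among the left hand sides also holds among the right hand sides. Such a relation is a row $h$ with $h\partial=0$, and the condition is $(hs)(o)=0$. This follows from $Hs=0$.
\end{proof}

\begin{ex}\label{ex:Koszul}
Let $f_1,\dots,f_n$ be a regular sequence in $\F[x^\pm]$ and let $2\le k\le n-2$. Put qubits in degree $k$ of its Koszul complex, and $X$ and $Z$ checks in degrees $k-1$ and $k+1$, as for the multivariate multicycle codes of \cite{MGK}. The complex is exact in all positive degrees \cite[Chapter 17]{Eis}. By exactness in degree $k$, a finite $Z$ error with zero syndrome is a sum of checks. A finite syndrome of any $Z$ error is a cycle of degree $k-1\ge1$, so it comes from a finite error. The same holds for $X$ errors, using degree $n-k$ of the Koszul complex of the $f_i(x^{-1})$. Hence, the code is topological and has no point charges. The choice $d=n=4$, $k=2$, $f_i=1+x_i$ gives the four-dimensional toric code, which encodes six qubits for every $L$.
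\end{ex}

A \emph{position} is a pair $(y,i)$ formed by a site $y$ and the index $i$ of a component. We say that it lies \emph{over} $y$. We order positions by the height of their site, breaking ties by the index. The \emph{leading position} of a function is the largest position at which it is non-zero, if there is one. Each position over $\N^d$ has only finitely many predecessors over $\N^d$.

Every submodule of $\F[x]^m$ has a \emph{Gr\"obner basis} \cite[Chapter 15]{Eis}. This is a finite subset $G$ such that each non-zero element of the submodule has the same leading position as $x^\alpha g$ for some $g\in G$ and $\alpha\in\N^d$. By cancelling leading positions repeatedly, we can write each element $v$ as a sum of such $x^\alpha g$, none of which reaches higher than $v$.

All of this applies equally to any other $w'\in(0,\infty)^d$ with rationally independent coordinates. We will need the following standard fact.

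\begin{lem}[Tilting]\label{lem:tilt}
If $w'$ is close enough to $w$, the non-zero elements of $M_+$ have the same set of leading positions for $w$ and for $w'$.
\end{lem}
\begin{proof}
Let $X$ and $X'$ be these two sets and let $G$ be a Gr\"obner basis of $M_+$ for $w$. If $w'$ is close to $w$, each element of $G$ has the same leading position in both orders, so $X\subset X'$.

Assume that the $w'$-leading position of some $v\in M_+$ is not in $X$. As long as the support of $v$ meets $X$, cancel the $w'$-largest position of the intersection by subtracting some $x^\alpha g$. This process terminates and never changes $v$ at its $w'$-leading position. It produces a non-zero element of $M_+$ vanishing on $X$, which contradicts the definition of $X$.
\end{proof}

\section{Reducing infinite syndromes}\label{sec:reduce}
A Gr\"obner basis erases any element of $M_+$ from the top without leaving $\N^d$. However, to choose the right element of the basis one needs to know where the walls of the orthant are. A local rule only sees a window, and the piece of the syndrome inside it is not an element of $M$. We therefore need to reduce infinite syndromes, confined by only some of the walls. This is the purpose of the present section, and it is where the absence of point charges is used.

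Assume that the code has no point charges. Fix $I\subset\{1,\dots,d\}$ and set
\[Q:=\left\{y\in\Z^d\colon y_j\ge0\text{ for all }j\in I\right\},\qquad Q_n:=\Big\{y\in Q\colon\sum_{j\in I}y_j\le n\Big\}.\]
A translation is \emph{free} if it does not change the coordinates in $I$. A position over $Q$ is \emph{reducible} if it is the leading position of an element of $M$ supported in $Q$, and \emph{standard} otherwise.

Any finite subset of $Q$ can be moved into $\N^d$ by a free translation. Hence, the reducible positions are the free translates of the leading positions of elements of $M_+$. In particular, each reducible position $\pi$ is the leading position of some $g_\pi\in M$ supported in $Q$, where all the $g_\pi$ are translates of elements of one finite set.

Let $w'=w-\varepsilon\mathbf 1_I$, with $\varepsilon>0$ chosen so that $w'$ has positive rationally independent coordinates and Lemma~\ref{lem:tilt} applies. For a function $v$ on $\Z^d$ we write
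\[\hgt(v):=\sup\{\langle w',y\rangle\colon y\in\supp v\},\]
with $\hgt(0)=-\infty$.

\begin{lem}[Height bound]\label{lem:height}
There exists $C_0$ such that for every $n$ and every $v:\Z^d\to\F^m$ which is supported on the standard positions over $Q_n$ and satisfies $\hgt(v)<\infty$ we have
\begin{equation}\label{eq:height}
\hgt(v)\le\hgt(Hv)+C_0.
\end{equation}
\end{lem}
\begin{proof}
In this proof leading positions refer to $w'$. First assume that $v$ is finite. After a free translation, $v\in\F[x]^m$. Fix $u_1,\dots,u_l\in\F[x]^m$ such that the $Hu_i$ are non-zero and form a Gr\"obner basis of $H(\F[x]^m)$, and let $C_0$ be an upper bound on all $\hgt(u_i)-\hgt(Hu_i)$. Expressing $Hv$ in this basis, we find $u\in\F[x]^m$ with $Hu=Hv$ and $\hgt(u)\le\hgt(Hv)+C_0$. By Lemma~\ref{lem:H}, $v-u\in M_+$. If $\hgt(v)>\hgt(u)$, the leading position of $v-u$ is that of $v$, which is standard. This contradicts Lemma~\ref{lem:tilt}, so Eq.~\eqref{eq:height} holds for finite $v$. In particular, $Hv\neq0$ for such $v\neq0$.

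We turn to the general case. Let $\Lambda$ be the ring of Laurent polynomials in the variables $x_j$ with $j\notin I$. Let $\Omega$ be the $\Lambda$-module of functions $f:\Z^d\to\F$ supported in $\{y\colon y_j=0\text{ for }j\in I\}$ with $\hgt(f)<\infty$. Every non-zero $a\in\Lambda$ acts bijectively on $\Omega$, and
\begin{equation}\label{eq:additive}
\hgt(af)=\hgt(a)+\hgt(f).
\end{equation}
Indeed, up to a monomial factor, $a=1-a'$ with $\hgt(a')<0$. Then $\hgt(a'f)<\hgt(f)$ for $f\ne0$, which gives Eq.~\eqref{eq:additive}, and the series $\sum_{i\ge0}(a')^if$ has finitely many non-zero terms at each site, which gives the inverse.

The standard positions over $Q_n$ form a finite number $k$ of orbits under free translations. Thus, the functions $v$ of the statement form a module $\Omega^k$, in which the finite ones form $\Lambda^k$. We choose non-zero $v_1,\dots,v_k\in\Lambda^k$ successively, so that $Hv_i$ vanishes on $O_1,\dots,O_{i-1}$, where $O_i$ denotes the orbit of the leading position of $Hv_i$. This is possible, since we impose $i-1<k$ linear equations over the domain $\Lambda$. By this triangular structure the $v_i$ are linearly independent. Their determinant therefore acts bijectively on $\Omega$, so any $v\in\Omega^k$ can be written as $v=\sum_if_iv_i$ with $f_i\in\Omega$.

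Assume $v\neq0$, set $\mu=\max_i(\hgt(f_i)+\hgt(Hv_i))$ and let $i$ be the smallest index attaining the maximum. Consider the restriction of $Hv=\sum_{i'}f_{i'}Hv_{i'}$ to $O_i$. The terms with $i'>i$ vanish, those with $i'<i$ have height less than $\mu$, and the term $i'=i$ has height exactly $\mu$ by Eq.~\eqref{eq:additive}. Hence, $\hgt(Hv)\ge\mu$. Applying the finite case to the $v_i$, we get
\[\hgt(v)\le\max_i\left(\hgt(f_i)+\hgt(v_i)\right)\le\mu+C_0\le\hgt(Hv)+C_0.\qedhere\]
\end{proof}

\begin{prop}[Reduction of a syndrome]\label{prop:reduce}
Let $s$ be a possibly infinite syndrome supported in $Q$. If $s$ has a leading position $\pi_0$ for $w$, then $\pi_0$ is reducible.
\end{prop}
\begin{proof}
Assume that $\pi_0$ is standard and let $y_0$ be its site. We first remove all reducible positions from the support of $s$, by iterating the operation
\[s\mapsto s-\sum_{\pi\text{ reducible}}s(\pi)g_\pi.\]
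The sum is locally finite. The operation preserves the equation $Hs=0$, keeps the support in $Q$ and only changes $s$ at positions smaller than $\pi_0$.

A reducible position is in the new support only if it is a non-leading position of $g_\pi$ for some reducible $\pi$ in the old support. Since the $g_\pi$ are translates of finitely many vectors, there is $\delta_0>0$ such that this position either lies over the same site as $\pi$ and has a smaller index, or is lower than $\pi$ by at least $\delta_0$. After $km$ iterations, all further changes therefore occur at height at most $\langle w,y_0\rangle-k\delta_0$. Thus, the iterates converge pointwise. Replacing $s$ by their limit, we may assume that it is supported on standard positions.

Let $s_n$ be the restriction of $s$ to $Q_n$, with $n$ so large that $y_0\in Q_n$. Since $\langle w',y\rangle=\langle w,y\rangle-\varepsilon\sum_{j\in I}y_j$, we have
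\[\langle w',y_0\rangle\le\hgt(s_n)\le\langle w,y_0\rangle,\qquad\hgt(s-s_n)\le\langle w,y_0\rangle-\varepsilon n.\]
As $Hs_n=-H(s-s_n)$ and $H$ has finite range, $\hgt(Hs_n)\to-\infty$ as $n\to\infty$. This contradicts Lemma~\ref{lem:height}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:rule}]
Assume that there is a sweep rule and let $s$ be a finite syndrome. Update repeatedly at the highest site of the support. By Definition~\ref{def:sweep}, the support stays in a fixed translate of $\N^d$, while its maximal height decreases strictly. The syndrome therefore vanishes after finitely many updates, and the sum of the corrections is a finite error with syndrome $s$.

Conversely, assume that there are no point charges and no sweep rule. The conditions on $g$ in Definition~\ref{def:sweep} only involve the restriction of $s$ to $B_r$. Hence, for each $r$ there is a syndrome $s^r$ with a peak at $o$ for the range $r$, such that no $g\in M$ satisfies these conditions. Let
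\[a^r_j:=\min\{z_j\colon z\in B_r\cap\supp s^r\}\le0.\]
Along a subsequence, $s^r$ converges pointwise to some $s$, and there is a set $I$ such that $a_j^r$ equals a constant $a_j$ for $j\in I$ and tends to $-\infty$ for $j\notin I$. By Lemma~\ref{lem:H}, $s$ is a syndrome. It is supported in
\[D:=\left\{y\colon\langle w,y\rangle\le0\text{ and }y_j\ge a_j\text{ for all }j\in I\right\}\]
and its leading position lies over $o$. By Proposition~\ref{prop:reduce}, applied after a translation, we can cancel this position by an element of $M$ supported in $D$. Doing so at most $m$ times, we find $g\in M$ supported in $D$ with $g(o)=s(o)$. Since $g$ is finite, it satisfies both conditions of Definition~\ref{def:sweep} for $s^r$ when $r$ is large in the subsequence. This is a contradiction.
\end{proof}

\section{Toom contours}\label{sec:Toom}
We next recall the combinatorial core of Toom's theorem \cite{Toom} (see \cite{SST} for a recent account). Our proof of Lemma~\ref{lem:contour} follows the version due to Berman and Simon \cite{BS} and G\'acs \cite{GacsToom}.

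Fix an integer $K\ge2$ and sets $\cN\subset\cB\subset\Z^d\times\{1,2,\dots\}$. We call the points of $\cN$ \emph{sources} and the last coordinate the \emph{level}. Throughout this section we assume that each $v=(z,k)\in\cB\setminus\cN$ has \emph{parents} $v^j=(z^j,k-1)\in\cB$ for $j\in\{0,\dots,d\}$, at distance at most $K/2$ from $v$, such that
\begin{equation}\label{eq:parents}
\langle w,z^0\rangle\ge\langle w,z\rangle+1,\qquad z^j_j\le z_j\quad(1\le j\le d).
\end{equation}
Sources have no parents. A set is \emph{$K$-connected} if it is connected when points at distance at most $K$ are declared adjacent. A \emph{walk} is a sequence in which consecutive points are at distance at most $1$.

\begin{lem}[Presence of a contour]\label{lem:contour}
There exists $\beta_0>0$, depending only on $w$ and $K$, such that every $v\in\cB$ lies in a finite $K$-connected set $\Gamma_v$ with $|\Gamma_v\cap\cN|\ge\beta_0|\Gamma_v|$.
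\end{lem}
\begin{proof}
Let $\gamma=1/(d+1)$ and consider the linear forms
\[\ell_0(z,k)=\langle w,z\rangle+d\gamma k,\qquad\ell_j(z,k)=-w_jz_j-\gamma k\quad(1\le j\le d).\]
They sum to zero, and $\ell_j(v^j)\ge\ell_j(v)+\gamma$ for all $j$ by Eq.~\eqref{eq:parents}. A \emph{fork} is a pair of parents of the same point. As the forms sum to zero and forks have diameter at most $K$, there is $\kappa=\kappa(w,K)>0$ such that $\sum_j\ell_j(u_j)\ge-\kappa$ whenever $u_0,\dots,u_d$ belong to one fork.

Link each point to its parents. Two points of level $k$ are in the same \emph{cluster} if they are connected by links within the levels at most $k$. Each source is a cluster by itself. We show by induction on $k$ that for any points $v_0,\dots,v_d$ of a cluster of level $k$ there is a finite $K$-connected set $\Gamma$ containing them, made of points linked to this cluster within the levels at most $k$, such that
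\begin{equation}\label{eq:span}
\gamma|\Gamma\setminus\cN|\le\kappa(|\Gamma\cap\cN|-1)-\sum_{j=0}^d\ell_j(v_j).
\end{equation}
Taking all the $v_j$ equal to $v$ then proves the lemma.

If the cluster is a source, which is always the case for $k=1$, we take $\Gamma$ to be that point. Otherwise, consider the clusters of level $k-1$ containing parents of its points. They form a connected graph, in which two clusters are adjacent if some fork meets both. Let $u_j=(v_j)^j$. Choose a minimal subtree of this graph containing the clusters of $u_0,\dots,u_d$, say with $q$ vertices, and choose a fork for each of its edges.

For each cluster $D$ of the tree and each $j$, set $u_{D,j}=u_j$ if $u_j\in D$. If $u_j\notin D$, let $u_{D,j}$ be the point in $D$ of the fork leading from $D$ towards the cluster of $u_j$. For fixed $j$ this uses exactly one point of each chosen fork, so
\begin{equation}\label{eq:poles}
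\sum_D\sum_j\ell_j(u_{D,j})\ge\sum_j\ell_j(u_j)-\kappa(q-1)\ge\sum_j\ell_j(v_j)+(d+1)\gamma-\kappa(q-1).
\end{equation}
By minimality there is some $u_j$ on either side of each edge, so both points of each chosen fork are among the $u_{D,j}$.

Apply the induction hypothesis to $u_{D,0},\dots,u_{D,d}$ for each $D$. The resulting sets are disjoint, since the clusters are distinct. Their union together with $v_0,\dots,v_d$ is a $K$-connected set $\Gamma$. Summing Eq.~\eqref{eq:span} over $D$ and using Eq.~\eqref{eq:poles} gives Eq.~\eqref{eq:span} for $\Gamma$.
\end{proof}

We need to control whole connected subsets of $\cB$, so we string several contours together.

\begin{lem}[Walks with many sources]\label{lem:walk}
There exists $\beta>0$, depending only on $w$ and $K$, such that the following holds for all $n\ge1$. If $\cB$ has a $K$-connected subset of diameter at least $n$, then some walk with $n$ steps visits at least $\beta n$ distinct sources.
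\end{lem}
\begin{proof}
Take a finite path in $\cB$ with steps of length at most $K$, whose ends are at distance at least $n$. For each point $v$ of the path let $n_v=|\Gamma_v|$, so that $\Gamma_v$ is contained in the ball of radius $Kn_v$ about $v$. By the Vitali covering lemma we can select disjoint balls among these, whose threefold enlargements cover the path. Assign to each point of the path the centre of an enlarged ball containing it, and erase loops from the resulting sequence. We obtain distinct centres $u_1,\dots,u_q$, with $u_i$ and $u_{i+1}$ at distance at most $4K(n_{u_i}+n_{u_{i+1}})$.

Let $\Sigma=\sum_in_{u_i}$. Walk from one end of the path to the other through $u_1,\dots,u_q$, going round a spanning tree of $\Gamma_{u_i}$ at each $u_i$. This takes $n'$ steps with $n\le n'\le16K\Sigma$. The sets $\Gamma_{u_i}$ are disjoint, so we visit at least $\beta_0\Sigma$ distinct sources. Cut the walk into at most $2n'/n$ pieces with at most $n$ steps each. One of them visits at least $\beta_0n/(32K)$ sources, and we extend it to exactly $n$ steps.
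\end{proof}

\section{Asynchronous sweeping}\label{sec:async}
From now on we fix a topological code and a sweep rule of range $r$. We increase $R$ if necessary, so that $R\ge r$ and the checks and corrections attached to $x$ also act within $x+B_R$. In this section we study the classical process underlying $\cL$.

Put independent Poisson clocks of rate $1$ at the sites of $\T$. Consider also a finite set of \emph{faults} in $\T\times(0,t]$, whose times differ from each other and from those of the rings. A \emph{trajectory} is a right-continuous family of errors $e(\tau)$ on $\T$ with $e(0)=0$, which changes only as follows. When the clock at $x$ rings, we update at $x$. At a fault $(x,\tau)$ we add an arbitrary error supported in $x+B_R$.

We identify $(x,i)\in\T\times\Z$ with the \emph{cell} $\{x\}\times(i-1,i]$, which is \emph{faulty} if it contains a fault. A set of cells is \emph{$\theta$-dense} if some walk in $\T\times\Z$ with $L$ steps visits at least $\theta L$ of its elements.

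\begin{prop}[Sparse faults are corrected]\label{prop:async}
There exist $\theta,c_1>0$ such that for all $L$ large enough and $t\ge0$ there is an event $\cG$, depending only on the clocks, with $\bbP(\cG)\ge1-(t+1)e^{-c_1L}$ and the following property. On $\cG$, for every set of faults whose faulty cells are not $\theta$-dense and every trajectory, $e(t+L)$ is a sum of checks.
\end{prop}

To prove this we pass to discrete time by a block construction, in the spirit of the arguments for monotone spin systems of Bramson and Gray \cite{BG}, Gray \cite{Gray} and Chakraborty and Lee \cite{CL}. Our process is not monotone, so we follow paths backwards in time instead of using a coupling.

Lift the clocks, the faults and the trajectory periodically to $\Z^d$, and set $S_\tau=\supp\partial e(\tau)$. An update or a fault at $y$ changes the syndrome only in $y+B_{2R}$, so for large $L$ its periodic copies do not interfere.

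We will choose a small $a\in(0,1)$ and a large integer $A$, depending only on $d$ and $r$. Let $\delta=\min\{|\langle w,y\rangle|\colon y\in B_r\setminus\{o\}\}$, fix an integer $J\ge1$ with $\delta aJ\ge1+\sum_jw_j$ and set $K=4rAJ+3$. For an integer $h\ge2R$, to be chosen last, let $T=Jh$. The \emph{block} $(z,k)\in\Z^d\times\{1,2,\dots\}$ is the set
\[\left(hz+\{0,\dots,h-1\}^d\right)\times((k-1)T,kT].\]
Let $U(z,k)$ be obtained by enlarging it by $2rAT+2R$ in space. Two such sets are disjoint if their blocks have different levels or are at distance at least $K$.

\begin{defi}[Irregular block]\label{def:irregular}
The block $(z,k)$ is \emph{irregular} if one of the following occurs for one of its sites $x$.
\begin{enumerate}
\item\label{fast} There is a sequence of $AT$ rings at decreasing times in $((k-1)T,kT]$, the first within distance $2r$ of $x$ and each of the others within distance $2r$ of the previous one.
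\item\label{slow} For some $n<aT$ there are sites $y_0=x,y_1,\dots,y_n$, with steps of length at most $r$, and times $kT=\tau_0\ge\tau_1\ge\dots\ge\tau_n>\tau_{n+1}=(k-1)T$, such that for each $i\le n$ the clock at $y_i$ does not ring in $(\tau_{i+1},\tau_i)$.
\end{enumerate}
\end{defi}

\begin{lem}[Irregular blocks are rare]\label{lem:rare}
One can choose $a$ and $A$ so that, for $L>Kh$, the probability that a given block is irregular is at most $h^d(2^{-AT}+Te^{-T/2})$. This event depends only on the clocks in $U(z,k)$.
\end{lem}
\begin{proof}
The second assertion is clear, and $U(z,k)$ projects injectively to the torus. Fix $x$. The expected number of sequences in \ref{fast} is at most $((4r+1)^dT)^{AT}/(AT)!$, which is at most $2^{-AT}$ if $A\ge2e(4r+1)^d$.

For \ref{slow}, split $((k-1)T,kT]$ into $T$ unit intervals. Record the sites $y_i$ and the intervals containing $\tau_1,\dots,\tau_n$. There are at most $(2r+1)^{dn}\binom{2T}{n}$ records. Each of them prescribes a silent clock in at least $T-n$ of the unit intervals, which has probability at most $e^{n-T}$. The sum over $n<aT$ is at most $T(2e^2(2r+1)^d/a)^{aT}e^{-T}$, which is at most $Te^{-T/2}$ for $a$ small enough.
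\end{proof}

We only consider the levels $k\le k_*:=\lceil(t+L)/T\rceil$. Let $\cN$ be the set of blocks $(z,k)$ which are irregular or for which $U(z,k)$ contains a fault. Let $\cB$ consist of $\cN$ and of all blocks $(z,k)$ with a site in $S_{kT}$. A block is \emph{active} if it contains a fault or a point $(x,\tau)$ with $x\in S_\tau$.

\begin{lem}[Parents of a block]\label{lem:parents}
The sets $\cN$ and $\cB$ satisfy the assumption of Section~\ref{sec:Toom}. Moreover, every active block is within distance $(K-1)/2$ of $\cB$.
\end{lem}
\begin{proof}
Let $(z,k)\notin\cN$ contain a point $(x,\tau)$ with $x\in S_\tau$, and fix $j\in\{1,\dots,d\}$. Starting from $(x,\tau)$, we go backwards in time until $(k-1)T$, staying in the support of the syndrome. We remain at the current site $y$ until we reach the time at which it entered the support. If this was due to an update at $y'$, then $y\in y'+B_r$. By Definition~\ref{def:sweep}\ref{wall}, just before the update there was a site of the support in $y'+B_r$ with $j$-th coordinate at most $y_j$, and we jump to it.

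The rings causing the jumps are arranged as in Definition~\ref{def:irregular}\ref{fast}, so there are fewer than $AT$ of them. The path therefore stays within distance $2rAT$ of $x$, where no fault changes the syndrome. It ends at a site $x^j\in S_{(k-1)T}$ with $x^j_j\le x_j$. As $S_0=\varnothing$, we have $k\ge2$. The block $(z^j,k-1)$ of $x^j$ belongs to $\cB$, satisfies $z^j_j\le z_j$ and is within distance $2rAJ+1=(K-1)/2$ of $(z,k)$. This proves the second assertion and provides the parents with $j\ge1$.

For the remaining parent we start from $x\in S_{kT}$. This time we stay at the current site $y$ until we reach a time at which either $y$ entered the support or its clock rang. In the first case $y$ was added by an update at a peak $y'$, which is higher than $y$ by Definition~\ref{def:sweep}\ref{top}. In the second case $y$ survived its own update, so it was not a peak, and the support contained a higher site $y'\in y+B_r$. In both cases we jump to $y'$. This site was in the support just before that time, is within distance $r$ of $y$ and is higher by at least $\delta$.

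As before, there are fewer than $AT$ jumps and no fault is met. By Definition~\ref{def:irregular}\ref{slow}, there are at least $aT$ jumps. The block $(z^0,k-1)\in\cB$ of the final site thus satisfies
\[\langle w,z^0-z\rangle\ge\delta aT/h-\sum_jw_j\ge1.\qedhere\]
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:async}]
Let $\beta$ be given by Lemma~\ref{lem:walk}, and set
\[\beta'=\frac{\beta}{2(2K+1)^d},\qquad n=\left\lfloor\frac{L}{2(K+1)T}\right\rfloor,\qquad\theta=\frac{\beta'}{4(K+1)T}.\]
Note that $K$ and $\beta'$ do not depend on $h$. Let $\cG$ be the event that no walk with $n$ steps visits $\beta n/2$ or more irregular blocks of level at most $k_*$.

Among the irregular blocks of such a walk we can select at least $\beta'n$ with disjoint sets $U$. These sets remain disjoint on the torus, since $(n+K)h<L$, so the corresponding events are independent. By periodicity it suffices to consider $L^d(k_*+2n)$ starting points. Hence, Lemma~\ref{lem:rare} gives
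\[1-\bbP(\cG)\le L^d(k_*+2n)\,3^{(d+1)n}\,2^{n+1}\left(h^d\left(2^{-AT}+Te^{-T/2}\right)\right)^{\beta'n}.\]
We fix $h$ so large that this is at most $2L^d(k_*+2n)e^{-n}$, which yields the desired bound for $L$ large.

Assume now that $\cG$ occurs and that the faulty cells are not $\theta$-dense. We claim that all $K$-connected subsets of $\cB$ have diameter less than $n$. Otherwise, by Lemmas~\ref{lem:walk} and~\ref{lem:parents}, some walk with $n$ steps visits at least $\beta n/2$ blocks whose sets $U$ contain a fault. Choose a faulty cell in each of these sets. A cell lies in at most $(2K+1)^d$ sets $U$, so we obtain at least $\beta'n\ge\theta L$ distinct cells. The cells chosen for two blocks at distance $i\ge1$ are at distance at most $(i+K)T$. We can therefore visit all of them in at most $(K+1)nT\le L/2$ steps. In particular, they remain distinct on the torus, where they form a $\theta$-dense set. This proves the claim. By Lemma~\ref{lem:parents}, it follows that
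\begin{equation}\label{eq:small}
\text{every $1$-connected set of active blocks has diameter less than $n+K$.}
\end{equation}

A \emph{move} is a fault or an update at a peak, up to time $t+L$. Every move lies in an active block. For each site $x$ and each maximal time interval in $[0,t+L]$ during which $x\in S_\tau$, declare equivalent all moves which change the syndrome at $x$ during the closure of this interval. Consider the classes of the equivalence relation generated in this way. Since $h\ge2R$, a class together with its intervals is contained in a $1$-connected set of active blocks. By Eq.~\eqref{eq:small}, each class is finite and, together with its intervals, spans a time of at most $(n+K+1)T<L$.

An update at a peak $x$ ends an interval of $x$, so it is equivalent to an earlier move. The first move of each class is therefore a fault, which occurs by time $t$. Consequently, all intervals end before time $t+L$. The changes of the syndrome at $x$ over the closure of one interval sum to zero, and each change at $x$ belongs to exactly one such closure. Thus, the errors added by the moves of one class sum to a finite error with zero syndrome. As the code is topological, this is a finite sum of checks.

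Finally, $L\Z^d$ acts freely on the classes, because they are finite. The error $e(t+L)$ on the torus is the sum of the projections of the errors of one class from each orbit, so it is a sum of checks.
\end{proof}

\section{Peierls bounds}\label{sec:Peierls}
We now return to the quantum dynamics. Set $\cV_x(\tau)=0$ for $\tau>t$. For a realisation $\omega$ of the clocks, let $\cE^\omega$ be the channel obtained by evolving with $\sum_x\cV_x(\tau)$ during $[0,t+L]$ and applying $\cR_x$ at each ring at $x$. By Duhamel's formula,
\begin{equation}\label{eq:average}
e^{L\cL}\cE_t=\mathbb E[\cE^\omega].
\end{equation}
We fix $\theta$ and $\cG$ as in Proposition~\ref{prop:async}.

\begin{lem}[Harmless insertions]\label{lem:scalar}
Let $\omega\in\cG$ and consider a set of faults whose faulty cells are not $\theta$-dense. Compose, in chronological order, the channels $\cR_x$ at the rings up to time $t+L$ and, at each fault $(x,\tau)$, an arbitrary linear map acting on the operators of the qubits in $x+B_R$. The composition maps each code state $\rho$ to a scalar multiple of $\rho$.
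\end{lem}
\begin{proof}
The map at a fault is a linear combination of maps $X\mapsto P_fXP_{f'}^\dagger$ with $f$ and $f'$ supported in $x+B_R$. Since $\rho$ is a code state, $\cR_x(P_e\rho P_{e'}^\dagger)$ vanishes unless $\partial e$ and $\partial e'$ agree on $x+B_r$. If they do, it is obtained, up to a phase, by updating both $e$ and $e'$ at $x$. The image of $\rho$ is therefore a linear combination of operators $P_{e(t+L)}\rho P_{e'(t+L)}^\dagger$, where $e$ and $e'$ are trajectories with the given faults. By Proposition~\ref{prop:async}, each of these is a multiple of $\rho$.
\end{proof}

For jump noise a union bound will suffice. For general noise the faults have no probability distribution, and we use a fault path expansion as in \cite{AB,AGP} instead. Expand $\cE^\omega$ in its Dyson series with respect to the noise, and regard each insertion of $\cV_x(\tau)$ as a fault at $(x,\tau)$. The series converges absolutely, as the system is finite. Grouping terms according to their set $N\subset\T\times\{1,\dots,\lceil t\rceil\}$ of faulty cells, we write $\cE^\omega=\sum_N\cE^\omega_N$.

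If $\|\cV_x(\tau)\|_\diamond\le\eta\le1$, then for every set $S$ of cells
\begin{equation}\label{eq:local}
\Big\|\sum_{N\supset S}\cE_N^\omega\Big\|_\diamond\le(e^\eta-1)^{|S|}\le(2\eta)^{|S|}.
\end{equation}
Indeed, the insertions outside $S$ are unconstrained. Resumming them leaves a channel between any two successive insertions in $S$. The terms with $n_u\ge1$ insertions in each cell $u\in S$ then have total norm at most $\prod_u\eta^{n_u}/n_u!$.

Any real function $F$ of $N$ can be written uniquely as $F(N)=\sum_{S\subset N}\hat F(S)$. We set $\|F\|_\eta=\sum_S|\hat F(S)|(2\eta)^{|S|}$, so that Eq.~\eqref{eq:local} gives
\begin{equation}\label{eq:F}
\Big\|\sum_NF(N)\cE^\omega_N\Big\|_\diamond\le\|F\|_\eta.
\end{equation}
This norm is not monotone in $F$. Rather than estimating it for the indicator of $\theta$-density, we use a larger event with a convenient structure.

\begin{lem}[Signed Peierls bound]\label{lem:signed}
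There exist $\eta,C_1>0$ such that the following holds for all $L$ large enough and $t\ge0$ with $\zeta:=(t+1)2^{-L/(\log L)^{C_1}}\le1$. There is a $\{0,1\}$-valued function $F$ with $\|F\|_\eta\le2\zeta$, which equals $1$ on all $\theta$-dense sets.
\end{lem}

We postpone its proof and first deduce the main result.

\begin{proof}[Proof of Theorem~\ref{th:memory}]
Consider case \ref{general}. Assume that $\zeta\le1$ and let $\omega\in\cG$. By Lemma~\ref{lem:scalar}, $\cE_N^\omega(\rho)$ is a multiple of $\rho$ whenever $F(N)=0$. Hence, by Eq.~\eqref{eq:F} and Lemma~\ref{lem:signed}, $\|\cE^\omega(\rho)-\xi\rho\|_1\le2\zeta$ for some scalar $\xi$. Taking traces gives $|1-\xi|\le2\zeta$, so $\|\cE^\omega(\rho)-\rho\|_1\le4\zeta$. For $\omega\notin\cG$ this distance is at most $2$. By Eq.~\eqref{eq:average},
\[\left\|e^{L\cL}\cE_t(\rho)-\rho\right\|_1\le4\zeta+2(t+1)e^{-c_1L}.\]
This also holds trivially if $\zeta>1$, and it proves \ref{general} with $C=C_1+1$.

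In case \ref{jump}, $e^{L\cL}\cE_t$ is the average, over the clocks and an independent Poisson process of faults of rate $p$ per site in $(0,t]$, of the channel which applies $\cR_x$ at the rings and $\Phi_x(\tau)$ at the faults. If $\cG$ occurs and the faulty cells are not $\theta$-dense, this channel fixes $\rho$, by Lemma~\ref{lem:scalar} and preservation of the trace. Cells are faulty independently with probability at most $\eta$. A union bound over walks and their subsets shows that the faulty cells are $\theta$-dense with probability at most
\[L^d(t+2L+2)\,3^{(d+1)L}\,2^{L+1}\eta^{\theta L}.\]
For $\eta$ small and $L$ large this is at most $(t+1)e^{-L}$, which concludes the proof.
\end{proof}

It remains to construct $F$. We use a hierarchy of boxes, as is common in the theory of fault tolerance \cite{Gacs01,AB}.

\begin{proof}[Proof of Lemma~\ref{lem:signed}]
The norm $\|\cdot\|_\eta$ is multiplicative on functions depending on disjoint sets of cells. Let $F_1,\dots,F_q$ be indicator functions of this kind, each of norm at most $1/(8q)$, and let $\nu\ge1$ be an integer. By M\"obius inversion, the indicator of $\sum_iF_i\ge\nu$ is a linear combination of the products $\prod_{i\in Y}F_i$ with $|Y|\ge\nu$, with coefficients of absolute value at most $2^{|Y|}$. Therefore,
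\begin{equation}\label{eq:many}
\left\|\mathbf 1_{\sum_iF_i\ge\nu}\right\|_\eta\le\sum_{j\ge\nu}q^j2^j(8q)^{-j}\le2^{-\nu}.
\end{equation}

Let $\lambda_1$ be a large integer and $\lambda_{k+1}=\lambda_k^{d+3}$. Identify $\T$ with $\{1,\dots,L\}^d$. A \emph{$k$-box} is the intersection of $\T\times\{1,2,\dots\}$ with a cube $\lambda_ku+\{1,\dots,\lambda_k\}^{d+1}$, where $u\in\N^{d+1}$. A $1$-box is \emph{bad} if it contains a faulty cell. A $(k+1)$-box is \emph{bad} if it contains at least $\lambda_k$ bad $k$-boxes. Let $b_k$ be the largest norm of the indicator that a given $k$-box is bad.

We have $b_1\le(1+2\eta)^{\lambda_1^{d+1}}-1$, so $b_1\le1/(8\lambda_2^{d+1})$ for $\eta$ small enough depending on $\lambda_1$. If $b_k\le1/(8\lambda_{k+1}^{d+1})$, then Eq.~\eqref{eq:many} gives
\[b_{k+1}\le2^{-\lambda_k}\le1/\left(8\lambda_{k+2}^{d+1}\right),\]
provided that $\lambda_1$ is large. By induction these bounds hold for all $k$.

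Let $n$ be minimal with $\lambda_{n-1}\ge(\log L)^2$. For $L$ large we have $\lambda_n\le(\log L)^{2(d+3)^2}$ and $b_n\le1/(16L^{d+1})$. Cut $\T\times\{1,2,\dots\}$ into \emph{slabs} of duration $\lambda_n\lceil L/\lambda_n\rceil\in[L,2L]$. Each slab is a union of at most $2L^{d+1}$ $n$-boxes, and we call it \emph{bad} if at least $\nu=\lceil L/\lambda_n^{d+2}\rceil$ of them are bad. Let $F$ be the indicator that some slab is bad. At most $t+1$ slabs can contain faulty cells, so Eq.~\eqref{eq:many} yields
\[\|F\|_\eta\le\left(1+2^{-\nu}\right)^{t+1}-1\le e^\zeta-1\le2\zeta\]
with $C_1=2(d+2)(d+3)^2$.

Assume that $F(N)=0$ and consider a walk with $L$ steps. Each faulty cell lies in a bad $1$-box. Hence, either it lies in a bad $n$-box, or for some $k<n$ it lies in a bad $k$-box whose $(k+1)$-box is not bad. The walk meets at most two slabs, so it visits at most $2(\nu-1)\lambda_n^{d+1}\le2L/\lambda_n$ cells of the first kind.

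For a given $k<n$, each $(k+1)$-box contains at most $\lambda_k^{d+2}=\lambda_{k+1}/\lambda_k$ cells of the second kind. The walk splits into at most $2L/\lambda_{k+1}$ pieces with at most $\lambda_{k+1}$ steps, and each piece meets at most $3^{d+1}$ such boxes, including the truncated ones. In total, the walk visits at most
\[2\cdot3^{d+1}L\sum_{k\ge1}\frac1{\lambda_k}\]
faulty cells. This is less than $\theta L$ if $\lambda_1$ is large enough, so $N$ is not $\theta$-dense.
\end{proof}

\appendix
\section{Exponential lifetime for arbitrary noise}
Here we justify Remark~\ref{rem:dither}. Let $\eta$ be as in Theorem~\ref{th:memory}. Let $\Delta_x$ be the completely depolarising channel on the qubits in $x+B_R$, and let $D$ be the dimension of their Hilbert space. The Lindbladian
\[\cL':=\cL+\eta\sum_{x\in\T}(\Delta_x-\id)\]
is again local, translation invariant and time independent.

Consider any noise of range $R$ with $\|\cV_x(\tau)\|_\diamond\le\eta/D^2$. The Choi matrix of $\Delta_x$ is $1/D$ times the identity. That of $\cV_x(\tau)/\eta$ is Hermitian and has norm at most $D\|\cV_x(\tau)\|_\diamond/\eta\le1/D$. Hence, $\Phi_x(\tau):=\Delta_x+\cV_x(\tau)/\eta$ is completely positive. It also preserves the trace, so it is a channel. Since
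\[\cL'+\sum_x\cV_x(\tau)=\cL+\eta\sum_x(\Phi_x(\tau)-\id),\]
Theorem~\ref{th:memory}\ref{jump} shows that $\cL'$ protects every code state against this noise, with read-out error at most $(t+1)e^{-cL}$.

\begin{thebibliography}{99}
\bibitem{AB} D. Aharonov and M. Ben-Or, \emph{Fault-tolerant quantum computation with constant error rate}, SIAM J. Comput. \textbf{38} (2008).
\bibitem{Ahn} C. Ahn, \emph{Extending quantum error correction: new continuous measurement protocols and improved fault-tolerant overhead}, Ph.D. thesis, California Institute of Technology, 2004.
\bibitem{AHHH} R. Alicki, M. Horodecki, P. Horodecki and R. Horodecki, \emph{On thermal stability of topological qubit in Kitaev's 4D model}, Open Syst. Inf. Dyn. \textbf{17} (2010).
\bibitem{AGP} P. Aliferis, D. Gottesman and J. Preskill, \emph{Quantum accuracy threshold for concatenated distance-3 codes}, Quantum Inf. Comput. \textbf{6} (2006).
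\bibitem{BDL} S. Balasubramanian, M. Davydova and E. Lake, \emph{A local automaton for the 2D toric code}, Quantum (2026), paper 2125.
\bibitem{BS} P. Berman and J. Simon, \emph{Investigations of fault-tolerant networks of computers}, Proceedings of the 20th ACM Symposium on Theory of Computing, 1988.
\bibitem{BG} M. Bramson and L. Gray, \emph{A useful renormalization argument}, Random walks, Brownian motion, and interacting particle systems, Birkh\"auser, 1991.
\bibitem{BH} S. Bravyi and J. Haah, \emph{Quantum self-correction in the 3D cubic code model}, Phys. Rev. Lett. \textbf{111} (2013).
\bibitem{CL} S. Chakraborty and J. Y. Lee, \emph{Renormalization for robust memory without synchronization} (2026), arXiv:2610.40651.
\bibitem{DKLP} E. Dennis, A. Kitaev, A. Landahl and J. Preskill, \emph{Topological quantum memory}, J. Math. Phys. \textbf{43} (2002).
\bibitem{DOA} N. Drechsler, Y. Oreg and D. Aharonov, \emph{Autonomous quantum memories from classical stochastic processes} (2026), arXiv:2610.05589.
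\bibitem{DST} G. D\"unnweber, G. Styliaris and R. Trivedi, \emph{Quantum memory and autonomous computation in two dimensions} (2026), arXiv:2601.20818.
\bibitem{Eis} D. Eisenbud, \emph{Commutative algebra with a view toward algebraic geometry}, Springer, 1995.
\bibitem{GacsToom} P. G\'acs, \emph{A new version of Toom's proof}, technical report, Boston University, 1995.
\bibitem{Gacs01} P. G\'acs, \emph{Reliable cellular automata with self-organization}, J. Stat. Phys. \textbf{103} (2001).
\bibitem{Gray} L. Gray, \emph{Toom's stability theorem in continuous time}, Perplexing problems in probability, Birkh\"auser, 1999.
\bibitem{Haah} J. Haah, \emph{Commuting Pauli Hamiltonians as maps between free modules}, Comm. Math. Phys. \textbf{324} (2013).
\bibitem{KP} A. Kubica and J. Preskill, \emph{Cellular-automaton decoders with provable thresholds for topological codes}, Phys. Rev. Lett. \textbf{123} (2019).
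\bibitem{MGK} F. A. Mian, O. Gwilliam and S. Krastanov, \emph{Multivariate multicycle codes for complete single-shot decoding} (2026), arXiv:2601.18879.
\bibitem{PCC} F. Pastawski, L. Clemente and J. I. Cirac, \emph{Quantum memories based on engineered dissipation}, Phys. Rev. A \textbf{83} (2011).
\bibitem{Pon} D. Ponarovsky, \emph{Local quantum fault tolerance without expansion} (2026), arXiv:2610.38847.
\bibitem{SBL} N. Selub, A. Bhardwaj and E. Lake, \emph{Local decoders for fault-tolerant quantum computation and translation-invariant stabilizer codes} (2026), arXiv:2609.11457.
\bibitem{SST} J. M. Swart, R. Szab\'o and C. Toninelli, \emph{Peierls bounds from Toom contours} (2022), arXiv:2202.10999.
\bibitem{Toom} A. L. Toom, \emph{Stable and attractive trajectories in multicomponent systems}, Multicomponent random systems, Dekker, 1980.
\bibitem{Uniform} \emph{Uniform stability of self-correcting quantum memories}, preprint, arXiv:2612.50839.
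\bibitem{VBK} M. Vasmer, D. E. Browne and A. Kubica, \emph{Cellular automaton decoders for topological quantum codes with noisy measurements and beyond}, Sci. Rep. \textbf{11} (2021).
\end{thebibliography}
\end{document}
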